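\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Nm}{N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fw}{\mathfrak w}
\newcommand{\Aff}{\mathbb A}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
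\newtheorem*{qM}{Question $M(d)$}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\title[Threefolds as set-theoretic complete intersections]
{Affine local complete intersection threefolds of large codimension
are set-theoretic complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic different from $2$, and let $I\subset k[X_1,\ldots,X_n]$ be a local complete intersection ideal of dimension three. We prove that $I$ is generated up to radical by $n-3$ elements if $n\geq 15$. Thus Murthy's question on set-theoretic complete intersections has an affirmative answer for threefolds of large codimension, with no hypothesis on the conormal module. In any dimension $d$ we obtain the same conclusion for $n\geq 5d$ under a condition on the class of the conormal module in $K_0$.
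\end{abstract}
\maketitle

\noindent{\it Mathematics Subject Classification: 14M10, 13C40, 13C10, 19A13}

\noindent{\it Keywords: Set-theoretic complete intersections, Conormal modules, Thickenings, Projective modules, Subresultants}

\section{Introduction}

Let $k$ be a field and $A=k[X_1,\ldots,X_n]$. An ideal $I\subset A$ of height $r$ is a \emph{set-theoretic complete intersection} if it has the same radical as an ideal generated by $r$ elements. Singularities can prevent this, as the union of two planes in $\Aff^4$ meeting at a point shows. There is no local obstruction when $I$ is a \emph{local complete intersection}, that is, locally generated by a regular sequence of length $r$. The following question, attributed to Murthy, asks whether there is a global one; see the survey \cite{Lyu89}.

\begin{qM}
Let $I\subset A$ be a local complete intersection ideal with $\dim A/I=d$. Is $I$ a set-theoretic complete intersection?
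\end{qM}

Ferrand \cite{Fer} and Szpiro \cite{Szp} answered $M(1)$ affirmatively for $n=3$, and Mohan Kumar \cite{MK} did so for every $n$. In positive characteristic, Cowsik and Nori \cite{CN} showed that curves need no local hypothesis at all. Boraty\'nski \cite{Bor} proved that the answer is affirmative in every dimension when the conormal module $I/I^2$ is free. Bloch, Murthy and Szpiro \cite{BMS} treated surfaces over the algebraic closure of a finite field, and smooth surfaces over algebraically closed fields under conditions on their zero-cycles. Lyubeznik \cite{Lyu92} obtained general upper bounds for the number of equations. We know of no earlier result in characteristic zero that applies to all local complete intersections, or to all smooth varieties, of some dimension $d\geq3$, even when $n$ is allowed to be large. Our main result is the following.

\begin{thmA}[see Theorem \ref{threefold}]
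Let $k$ be algebraically closed of characteristic different from $2$. If $n\geq15$, then every local complete intersection ideal $I\subset k[X_1,\ldots,X_n]$ of dimension $3$ is a set-theoretic complete intersection.
\end{thmA}

In particular, every smooth complex affine threefold becomes a set-theoretic complete intersection once enough coordinates are added to the ambient space. We do not settle $M(d)$ in general. Threefolds with $5\leq n\leq14$ are not covered, and for $d\geq4$ we need a hypothesis, which we now describe.

Put $R=A/I$. Let $H(R)\subset K_0(R)$ be the subgroup generated by the classes $[R/J]$, where $J\subset R$ is a local complete intersection ideal of positive height and $J/J^2$ is free over $R/J$. The next result extends Boraty\'nski's theorem in large codimension.

\begin{thmB}[see Theorem \ref{criterion}]
Let $k$ be an infinite field and let $I\subset k[X_1,\ldots,X_n]$ be a local complete intersection ideal of height $r$ and dimension $d\geq1$, with $n\geq5d$. If $[I/I^2]-[R^r]\in H(R)$, then $I$ is a set-theoretic complete intersection.
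\end{thmB}

Our argument resembles the work of Garg and Gupta \cite{GG} on unimodular rows over graded subalgebras of $R[t]$, which continues work of Suslin and Rao. They show that raising a coordinate to a power acts as a multiplication on an abelian group. They then prove that the group is divisible, and finish with Suslin's factorial theorem \cite{Sus}. Our proof has three similar steps, though it uses none of their theorems. Here the group is $K_0(R)$, and an $\ell$-th power multiplies the classes of height $c$ that we construct by $\ell^c$. Divisibility is needed for the Picard groups of curves. The factorial theorem enters through the result of Boraty\'nski.

By that result, it is enough to find a local complete intersection ideal $I'\subset I$ with the same radical and with free conormal module. Ferrand's construction raises one normal coordinate to the $\ell$-th power. It changes the conormal class by $[M^{\ell}]-[M]$ for a line bundle $M$. This suffices for curves, but it has no effect on the class if $\Pic R=0$.

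We therefore take the power on a finite cover $\Spec R[z]/(p)$ of $\Spec R$. The idea of transferring power maps from covers comes from the proofs of the Adams conjecture in topology \cite{Qui,BG}. The algebraic difficulty is ramification: a ramified fibre has nilpotent elements, so its power map has too many zeros. Proposition \ref{system} overcomes this when the line bundle is trivial along the ramification locus. The missing equations are powers of the classical principal subresultants.

It remains to produce enough such line bundles. Given $J\subset R$ of height $c$ with $J/J^2$ free, Lemma \ref{sheets} constructs a cover containing $c$ divisors that avoid the ramification locus and meet exactly in a copy of $V(J)$. The resulting changes of the conormal class are $\pm(\ell^c-1)[R/J]$, and two values of $\ell$ give $\pm[R/J]$. This proves Theorem B. For a threefold over an algebraically closed field, we show that $H(R)$ contains every class of rank zero and trivial determinant, and Theorem A follows.

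Section 2 collects the known results that we use. Section 3 constructs thickenings from ramified covers, and Section 4 constructs the covers. Section 5 contains the main theorems, an example and some questions.

\medskip
\noindent{\bf All rings are commutative and Noetherian, and projective modules are finitely generated. The field $k$ is infinite, $A=k[X_1,\ldots,X_n]$, and $I\subset A$ is a local complete intersection ideal of height $r$ and dimension $d=n-r$. Except in \S\ref{koszul} and Section 4, $R$ denotes $A/I$.}

\section{Preliminaries}

A \emph{geometric point} is a point with values in an algebraically closed field $\Omega$. Tensor powers of an invertible module $L$ are written $L^\ell$. We use three standard theorems, for which see \cite{Bass,Lam}.
\begin{itemize}
\item Over a ring of dimension $d$, a projective module of rank greater than $d$ has a free summand of rank one (Serre).
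\item Such a module is determined up to isomorphism by its class in $K_0$ (Bass).
\item Projective $A$-modules are free (Quillen, Suslin).
\end{itemize}
In particular, over a ring of dimension one, a projective module of constant positive rank is determined by its rank and its determinant.

\subsection{Thickenings}
A \emph{thickening} of $I$ is a local complete intersection ideal $I'\subset I$ of $A$ with $\sqrt{I'}=\sqrt I$. The $R$-module $I'/II'$ is projective of rank $r$, and we put
\[
\gamma(I')=[I'/II']-[R^r]\in K_0(R).
\]
The following theorem is a consequence of Suslin's factorial theorem; see \cite{Bor} and \cite[Theorem 2.2]{Mur}.

\begin{theorem}[Boraty\'nski]\label{bor}
Let $J$ be an ideal of a ring such that $J=(f_1,\ldots,f_r)+J^2$. Then $(f_1,\ldots,f_{r-1})+J^{(r-1)!}$ is a quotient of a projective module of rank $r$.
\end{theorem}

\begin{lemma}\label{finish}
If $r>d$ and $\gamma(I')=0$ for some thickening $I'$, then $I$ is a set-theoretic complete intersection.
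\end{lemma}

\begin{proof}
By the theorem of Bass, $I'/II'$ is free. Since $I/I'$ is nilpotent, $I'/I'^2$ is generated by $r$ elements. Apply Theorem \ref{bor} to $I'$ and use the theorem of Quillen and Suslin.
\end{proof}

\subsection{Koszul classes}\label{koszul}
In this subsection $R$ is any ring. Every perfect complex has a class in $K_0(R)$. We use excision in the following form \cite[Theorem 2.6.3]{TT}. Two perfect complexes that are acyclic outside a closed set $\Gamma$, and isomorphic on a neighbourhood of $\Gamma$, are isomorphic in the derived category. Moreover, a perfect complex supported on a disjoint union of two closed sets is the direct sum of perfect complexes supported on each of them.

Let $x=(x_1,\ldots,x_c)$ with $c\geq1$, and let $J$ be an ideal with $J=(x)+J^2$. Then $J/(x)$ is generated by an idempotent. Hence $V(J)$ is open and closed in $V(x)$, and $J=(x)$ on a neighbourhood of $V(J)$. Let $K(x;J)$ be the summand of the Koszul complex $K(x)$ supported on $V(J)$, and let $\kappa(x;J)\in K_0(R)$ be its class.

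\begin{lemma}\label{kappa}
\begin{enumerate}
\item If $y\equiv x\pmod{J^2}$, then $\kappa(y;J)=\kappa(x;J)$.
\item If $J=(x)$, then $\kappa(x;J)=0$.
\item There is an ideal $J'=(x)+J'^2$ with $\kappa(x;J')=-\kappa(x;J)$.
\item If $J$ is a local complete intersection ideal of height $c$, then $\kappa(x;J)=[R/J]$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a neighbourhood of $V(J)$ we have $y=x(1+C)$ for a matrix $C$ with entries in $J$. This matrix $1+C$ is invertible near $V(J)$, which gives (1). The class of $K(x)$ is $\sum_i(-1)^i\binom ci=0$. This gives (2), and also (3) if $J'$ is defined by the complementary idempotent. In (4), the sequence $x$ is regular at every point of $V(J)$.
\end{proof}

\subsection{General position}

\begin{lemma}\label{generic}
Let $N$ be a projective $R$-module of rank $s$.
\begin{enumerate}
\item If all fibres of a finitely generated $R$-module $M$ have dimension at most $s-d$, then there is a surjection $N\to M$.
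\item If $s=d=3$, there is a map $N\to R^2$ that is nonzero at every point and surjective outside a closed set of dimension at most one.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be a finite-dimensional $k$-subspace generating the relevant module of homomorphisms. Since $N$ is projective, $V\otimes\bar k$ maps onto the space of linear maps between the fibres at each $\bar k$-point of $\Spec R$.

In (1), the nonsurjective linear maps have codimension at least $d+1$. The set of pairs consisting of a point and an element of $V\otimes\bar k$ that is not surjective there therefore has dimension less than $\dim V$. In (2), the maps of rank at most one have codimension $2$, and the zero map has codimension $6$. The corresponding sets of pairs have dimensions at most $\dim V+1$ and $\dim V-3$. In both cases the good maps contain a dense open subset of the affine space $V$. This subset has a $k$-point because $k$ is infinite.
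\end{proof}

\section{Some preparatory results}

In this section we construct thickenings from line bundles on finite covers. We first record a conductor argument.

\begin{lemma}\label{conductor}
Let $E\subset E'$ be a finite extension of rings, $\fb$ an ideal of $E$, and $g\in\sqrt{\fb E'}$. Suppose that, for each $f\in\fb$, the image of $g$ in $E'_f$ lies in $E_f$. Then a positive power of $g$ lies in $E$.
\end{lemma}

\begin{proof}
The finite $E$-module $E[g]/E$ is supported on $V(\fb)$, so $\fb^eE[g]\subset E$ for some $e$. Every prime of $E[g]$ lies under a prime of $E'$, so $g\in\sqrt{\fb E[g]}$. Thus a power of $g$ lies in $\fb^eE[g]$.
\end{proof}

\begin{definition}\label{admissible}
An \emph{admissible triple} $(p,L,\delta)$ over a ring $\Lambda$ consists of a monic polynomial $p\in\Lambda[z]$ of degree $m\geq1$, an invertible module $L$ over $B=\Lambda[z]/(p)$, and an element $\delta\in L$ such that
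\[
L=B\delta+p'L,
\]
where $p'$ is the derivative of $p$. Its \emph{width} is $m+e$, where $e$ is the largest number of roots of $p$ at which $\delta$ vanishes over a geometric point of $\Spec\Lambda$.
\end{definition}

The condition says that $\delta$ vanishes only at simple roots of $p$. Each $L^{\ell}$ is a projective $\Lambda$-module of rank $m$, and $[L^\ell]$ denotes its class in $K_0(\Lambda)$.

\begin{proposition}\label{system}
Let $(p,L,\delta)$ be an admissible triple of degree $m$ over a reduced ring $\Lambda$, and let $\ell\geq2$. There are projective $\Lambda$-modules $P,F$ of rank $2m$ and a linear map $\phi\colon F\to\Sym(P)$ with the following properties.
\begin{enumerate}
\item The ideal generated by $\phi(F)$ is contained in the ideal $(P)$ and has radical $(P)$.
\item $[F]-[P]=[L^{-\ell}]-[L^{-1}]$ in $K_0(\Lambda)$.
\item At a geometric point over which $\delta$ vanishes at $e$ roots of $p$, the cokernel of the linear part $F\to P$ of $\phi$ has dimension at most $m+e$.
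\end{enumerate}
\end{proposition}

\begin{proof}
Put $P=\Hom_\Lambda(L\oplus B,\Lambda)$. For a $\Lambda$-algebra $O$, write $B_O=B\otimes_\Lambda O$ and $L_O=L\otimes_\Lambda O$. The $O$-points of $\Spec\Sym(P)$ are the pairs $(\xi,\eta)\in L_O\times B_O$. Let $X$ be the closed subscheme given by
\begin{equation}\label{curve}
\xi^\ell=\eta\,\delta^\ell\qquad\text{in }L_O^\ell .
\end{equation}
This equation defines a linear map $\Hom_\Lambda(L^\ell,\Lambda)\to\Sym(P)$ whose image generates the ideal of $X$. We shall find $m$ further functions that cut out the zero section in $X$.

For a point $(\xi,\eta)$ of $X$, let $\fa\subset B_O$ be the ideal generated by $\eta$ and $\xi L_O^{-1}$. At a geometric point put $\nu(\xi,\eta)=\dim_\Omega B_\Omega/\fa$. This is the fibre dimension of a finite module on $X$. Hence
\[
X_j=\{\nu\geq j\},\qquad 0\leq j\leq m,
\]
is closed, and we give it the reduced structure. Then $X_0=X_{\rm red}$, and $X_m$ is the zero section. We claim that, for $0\leq j<m$, some regular function on $X_j$ has zero set exactly $X_{j+1}$.

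\medskip\noindent
{\bf Step 1:} {\it A parametrization of $X$.}
Let $\Aff(B)\cong\Aff^m_\Lambda$ be the scheme whose $O$-points are the elements $t\in B_O$. Consider the morphism
\[
\theta\colon\Aff(B)\to X,\qquad t\mapsto(t\delta,t^\ell).
\]
Let $(\xi,\eta)$ be a geometric point of $X$, and write $B_\Omega$ as a product of local rings. On a factor where $\delta$ generates $L$, the equation $\theta(t)=(\xi,\eta)$ has the unique solution $t=\xi/\delta$. Any other factor is $\Omega$ itself, by admissibility. There $\delta=\xi=0$, and the solutions are the $\ell$-th roots of $\eta$. Thus $\theta$ is surjective, and
\begin{equation}\label{ideal}
\fa=(t)\qquad\text{at the geometric point }\theta(t).
\end{equation}
In particular $\theta(t)=0$ only if $t=0$. The coordinates of $\theta$ are homogeneous of positive degree in those of $t$. The quotient of the coordinate ring of $\Aff(B)$ by the ideal that they generate is therefore a finite $\Lambda$-module. Induction on the degree shows that $\theta$ is finite.

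\medskip\noindent
{\bf Step 2:} {\it A function on a finite cover of $X_j$.}
Let $W_j$ be the affine scheme whose $O$-points are the triples $(h,q,u)$ such that $p=hq$ in $O[z]$, the polynomials $h,q$ are monic of degrees $j,m-j$, and $u\in O[z]/(q)$. The scheme of such factorizations is finite over $\Lambda$. Multiplication by $h$ identifies $O[z]/(q)$ with a direct summand of the $O$-module $B_O$. Hence
\[
\rho\colon W_j\to X,\qquad (h,q,u)\mapsto\theta(hu)
\]
is finite. By \eqref{ideal}, at geometric points we have
\[
\nu(\rho(h,q,u))=j+\dim_\Omega\Omega[z]/(q,u).
\]
Conversely, if $\nu(\theta(t))\geq j$, then $p$ and $t$ have a common monic factor of degree $j$. So the image of $\rho$ is $X_j$. The preimage of $X_{j+1}$ is the zero set of
\[
g=\Nm(u)^\ell,
\]
where $\Nm$ is the norm from $O[z]/(q)$ to $O$.

\medskip\noindent
{\bf Step 3:} {\it Descent of a power of $g$.}
Let $\Spec O$ be an affine open subset of $X_j\setminus X_{j+1}$, with its tautological point $(\xi,\eta)$. Since $O$ is reduced and the fibre dimension of $B_O/\fa$ is constantly $j$, this module is projective of rank $j$. The elements $1,z,\ldots,z^{j-1}$ form a basis in each fibre, so they form a basis. It follows that $\fa=(h)$ for a monic $h\in O[z]$ of degree $j$, and that $p=hq$ with $q$ monic. Write $\xi=h\xi_1$. The element $\xi_1$ is uniquely determined in $L_O/qL_O$.

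Since $p'\in(h,q)$, admissibility shows that $\Spec O[z]/(q)$ is covered by the open set where $\delta$ generates $L$ and the open set where $h$ is invertible. On these two sets consider, respectively, the functions
\[
(\xi_1/\delta)^\ell\qquad\text{and}\qquad\eta/h^\ell .
\]
They agree on the intersection by \eqref{curve}, so they define an element $w\in O[z]/(q)$.

Let $(\tilde h,\tilde q,u)$ be a geometric point of $W_j$ over $\Spec O$. At this point the ideal $\fa=(\tilde hu)$ is contained in $(\tilde h)$, and both have colength $j$. Hence $h=\tilde h$ there. It follows that $\xi_1=u\delta$ and $\eta=h^\ell u^\ell$ modulo $q$, so $w=u^\ell$. Thus $g$ and the pullback of $\Nm(w)\in O$ agree at all geometric points over $\Spec O$.

We may now apply Lemma \ref{conductor} to the coordinate rings of $X_j$ and $(W_j)_{\rm red}$, with $\fb$ the ideal of $X_{j+1}$. A positive power of $g$ descends to $X_j$, and this proves the claim.

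\medskip
Lift these $m$ functions to $g_0,\ldots,g_{m-1}\in\Sym(P)$. Each vanishes on the zero section. Since $\Lambda$ is reduced, each has constant term zero. Put
\[
F=\Hom_\Lambda(L^\ell,\Lambda)\oplus\Lambda^m
\]
and define $\phi$ by \eqref{curve} and the $g_j$. Then (1) holds.

Because $B=\Lambda[z]/(p)$ with $p$ monic, we have $\Hom_\Lambda(B,\Lambda)\cong B$ as $B$-modules. Thus $\Hom_\Lambda(L^i,\Lambda)\cong L^{-i}$, which gives (2).

Finally, the linear part of \eqref{curve} is $(\xi,\eta)\mapsto-\eta\delta^\ell$. Its kernel at the given geometric point has dimension $m+e$, which gives (3).
\end{proof}

We now substitute the generators of a thickening into these equations.

\begin{proposition}\label{thicken}
Let $(p,L,\delta)$ be an admissible triple over $R$ of width at most $r-d$, and let $\ell\geq2$. For every thickening $I'$ of $I$ there is a thickening $I''$ with
\[
\gamma(I'')=\gamma(I')+[L^{-\ell}]-[L^{-1}].
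\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be the $I$-adic completion of $A$. It is a regular ring, and $I\Lambda$ lies in its Jacobson radical. Lift $p$ to a monic polynomial over $\Lambda$. The corresponding finite algebra is $I$-adically complete, so $L$ and $\delta$ also lift. The lifted triple is admissible by Nakayama's lemma.

Let $\phi\colon F\to\Sym(P)$ be given by Proposition \ref{system}. Let $K$ be the ideal generated by $\phi(F)$, and put $T=\Sym(P)/K$. Then $T=\Lambda\oplus\fn$ with $\fn$ a nilpotent ideal, and $\fn/\fn^2$ is the cokernel of the linear part of $\phi$. The ring $\Sym(P)$ is regular, and $K$ is locally generated by $2m$ elements and has radical $(P)$. These elements form a regular sequence, so $K/K^2\cong F\otimes T$.

Lift $I'/II'$ to a projective $\Lambda$-module $N$ of rank $r$. The isomorphism $N/IN\cong I'/II'$ lifts to a surjection
\[
\sigma\colon N\to I'\Lambda .
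\]
By Proposition \ref{system}(3) and Lemma \ref{generic}(1), there is a surjection $N/IN\to(\fn/\fn^2)\otimes_\Lambda R$. Lift it to a map $N\to\fn$. By Nakayama's lemma and the nilpotence of $\fn$, the induced map $\Sym(N)\to T$ is surjective. Its kernel $K'$ satisfies $(N)^e\subset K'\subset(N)$ for some $e$.

We compare the two presentations of $T$. Lift $N\to T$ to a linear map $N\to\Sym(P)$. Subtracting this lift is a change of variables in $\Sym(P\oplus N)$, after which the kernel of the map to $T$ becomes $(K,N)$. The same applies with $P$ and $N$ interchanged. Computing the conormal module of this kernel in both ways gives
\[
(F\otimes T)\oplus(N\otimes T)\cong K'/K'^2\oplus(P\otimes T).
\]
Tensor along $T\to\Lambda\to R$. We find that $F'=(K'/K'^2)\otimes_TR$ is projective of rank $r$, and that
\begin{equation}\label{classF}
[F']=[I'/II']+[L^{-\ell}]-[L^{-1}].
\end{equation}

Extend $\sigma$ to a surjection of $\Lambda$-algebras $\Sym(N)\to\Lambda$. The ideal $\sigma(K')$ lies between $I'^e\Lambda$ and $I'\Lambda$. So it equals $I''\Lambda$ for an ideal $I''$ of $A$ with $I'^e\subset I''\subset I'$. Since $\sigma(N)\subset I\Lambda$, the map $\sigma$ induces a surjection $F'\to I''/II''$. Hence $I''$ is generated by $r$ elements at each prime containing it. It has height $r$ there and $A$ is regular, so $I''$ is a thickening. The surjection $F'\to I''/II''$ is then an isomorphism, as both modules are projective of rank $r$. The result follows from \eqref{classF}.
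\end{proof}

\section{Covers attached to ideals with free conormal module}

In this section $R$ is any ring, and $J=(a_1,\ldots,a_c)+J^2$ is an ideal of $R$ with $c\geq1$. Our aim is to find an admissible triple whose class is a known multiple of $\kappa(a;J)$.

The set $V(J)$ is only an open and closed part of $V(a_1,\ldots,a_c)$. We shall make a copy of it the full intersection of $c$ divisors on a cover. The divisors and their partial intersections are constructed one at a time, starting from the smallest.

Write $[c]=\{1,\ldots,c\}$, and $x_T=(x_j)_{j\in T}$ for $T\subset[c]$. Intersections of closed sets below are set-theoretic.

\begin{lemma}\label{sheets}
There exist $p\in R[z]$, elements $x_1,\ldots,x_c\in R$ and, for each nonempty $T\subset[c]$, an ideal $J_T\subset R$ and an element $\tau_T\in R$, with the following properties. Put
\[
\Gamma_T=V(J_T)\subset\Spec R,\qquad
\fc_T=(J_T,(z-\tau_T)^2)\subset R[z],\qquad
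D_T=V(\fc_T).
\]
\begin{enumerate}
\item[(a)] $J_T=(x_T)+J_T^2$.
\item[(b)] $p\equiv z-\tau_T\pmod{\fc_T}$.
\item[(c)] $D_T\cap D_{T'}=D_{T\cup T'}$ for all $T,T'$, and $\Gamma_T\cap\Gamma_{T'}=\Gamma_{T\cup T'}$ if $T\cap T'\neq\emptyset$.
\item[(d)] $J_{[c]}=J$ and $x_j\equiv a_j\pmod{J^2}$ for all $j$. For $T\neq[c]$, the ideal $J_T$ is generated by a sequence congruent to $x_T$ modulo $J_T^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $D_T$ is the graph of $\tau_T$ over $\Gamma_T$. Also, (b) implies that $p$ and $p'-1$ lie in $(J_T,z-\tau_T)$. In particular
\begin{equation}\label{derivative}
(p'-1)p\in\fc_T .
\end{equation}

We construct the data for a growing family $\mathcal F$ of nonempty subsets, closed under passing to larger subsets. For $\mathcal F=\{[c]\}$ take $p=z$, $\tau_{[c]}=0$ and $x=a$.

Suppose that (a)--(d) hold for the members of $\mathcal F$. Let $S$ be maximal among the nonempty subsets not in $\mathcal F$, and fix $j\in S$. We shall adjoin $S$ to $\mathcal F$. Until then, $T$ and $T'$ range over $\mathcal F$. Every set strictly containing $S$ belongs to $\mathcal F$, and $S\cup T\supsetneq S$ for every $T\in\mathcal F$.

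\medskip\noindent
{\bf Step 1:} {\it The choice of $\tau_S$.}
Give $U=\bigcup_{T\ni j}D_T$ its reduced structure. It is finite over $R$. It is unramified over $R$, because $p=0$ and $p'=1$ on it.

The map $U\to\Spec R$ is also injective on geometric points. Indeed, suppose that points of $D_T$ and $D_{T'}$, with $j\in T\cap T'$, have the same image. By (c) this image lies in $\Gamma_{T\cup T'}$. The point of $D_{T\cup T'}$ above it lies on both graphs, so it equals both of the given points.

Therefore $U\to\Spec R$ is a closed immersion, and $z=\sigma_0$ on $U$ for some $\sigma_0\in R$. In the ring $R/\bigcap_{T\ni j}J_T^2$, the element $p(\sigma_0)-x_j$ is nilpotent and $p'(\sigma_0)$ is a unit. By Hensel's lemma there is $\sigma\in R$ such that $z=\sigma$ on $U$ and
\[
p(\sigma)\equiv x_j\pmod{J_T^2}\qquad\text{for all }T\ni j .
\]
Replace $x_j$ by $p(\sigma)$. This preserves (a)--(d). We put $\tau_S=\sigma$.

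\medskip\noindent
{\bf Step 2:} {\it The locus to be avoided.}
Define
\[
\fu=\bigcap_T\fc_T,\qquad
\fh=R\cap\bigl(\fu+((z-\sigma)^2)\bigr),\qquad
\fw=\fh\cap\bigcap_{T\cap S\neq\emptyset}J_T^2 .
\]
Let $E_T=V(J_T,\sigma-\tau_T)$ be the locus over which the graph of $\sigma$ meets $D_T$. The ring $R[z]/(\fu,(z-\sigma)^2)$ is a finite extension of $R/\fh$, so $V(\fh)=\bigcup_TE_T$. Consequently
\[
V(\fw)=\bigcup_TE_T\ \cup\bigcup_{T\cap S\neq\emptyset}\Gamma_T .
\]
The function $x_j=p(\sigma)$ vanishes on every $E_T$, and $x_i$ vanishes on $\Gamma_T$ for $i\in T$. Hence
\begin{equation}\label{excess}
\text{at each point of $V(\fw)$, some $x_i$ with $i\in S$ vanishes.}
\end{equation}

Put $Y=\bigcup_{T'\supsetneq S}\Gamma_{T'}$. It is contained in $V(\fw)\cap V(x_S)$. We claim that
\begin{equation}\label{meet}
E_T\cap Y\subset\Gamma_{S\cup T}\ \text{ for all }T,\qquad
\Gamma_T\cap Y\subset\Gamma_{S\cup T}\ \text{ if }T\cap S\neq\emptyset .
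\end{equation}
The second inclusion follows directly from (c). For the first, take a point of $E_T\cap\Gamma_{T'}$ with $T'\supsetneq S$. Since $j\in T'$, the point above it on the graph of $\sigma$ lies in $D_T\cap D_{T'}=D_{T\cup T'}\subset D_{S\cup T}$. This proves \eqref{meet}.

Let $G$ be either $E_T\cap V(x_S)$, or $\Gamma_T\cap V(x_S)$ with $T\cap S\neq\emptyset$. Then $G\subset V(x_{S\cup T})$, and $\Gamma_{S\cup T}$ is open in $V(x_{S\cup T})$ by (a). By \eqref{meet}, the set $G\setminus Y=G\setminus\Gamma_{S\cup T}$ is closed. Setting $\fe=(x_S)+\fw$, we conclude that
\[
V(\fe)=Y\sqcup Y'
\]
for a closed set $Y'$.

\medskip\noindent
{\bf Step 3:} {\it The choice of $J_S$.}
Choose $t\in R$ lifting the idempotent of $R/\fe^2$ that is $0$ on $Y$ and $1$ on $Y'$. Put
\[
J_S=(x_i+t: i\in S).
\]
At a point of $\Gamma_S\cap V(\fw)$ we have $t=0$ by \eqref{excess}. All $x_i$ with $i\in S$ then vanish there, so the point lies in $Y$. Conversely $Y\subset\Gamma_S$. Thus
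\begin{equation}\label{exact}
\Gamma_S\cap V(\fw)=Y .
\end{equation}

By \eqref{meet} and \eqref{exact}, we have $\Gamma_S\cap\Gamma_T=\Gamma_{S\cup T}$ whenever $T$ meets $S$. For arbitrary $T$, the set $D_S\cap D_T$ is the graph of $\sigma$ over $\Gamma_S\cap E_T\subset\Gamma_{S\cup T}$. The graph of $\sigma$ over $\Gamma_{S\cup T}$ is $D_{S\cup T}$, which lies in both $D_S$ and $D_T$. Hence $D_S\cap D_T=D_{S\cup T}$. So (c) holds for $\mathcal F\cup\{S\}$.

At a prime in $Y$ we have $t\in\fe^2$ locally. Nakayama's lemma gives $J_S+\fw=\fe$ there, and so $t\in(J_S+\fw)^2\subset J_S^2+\fw$ there. At every other prime, $J_S^2+\fw$ is the unit ideal by \eqref{exact}. Therefore
\begin{equation}\label{split}
t=t_1+t_2\qquad\text{with }t_1\in J_S^2,\ t_2\in\fw .
\end{equation}

\medskip\noindent
{\bf Step 4:} {\it The correction of $p$ and $x$.}
We work first in $R[z]/(\fc_S+\fu)$. The ideals $J_S$ and $\fw$ vanish in this ring. By \eqref{split} so does $t$, and hence so does $p(\sigma)=x_j=(x_j+t)-t$. Thus $p=p'(\sigma)(z-\sigma)$ in this ring. The element $p'(\sigma)$ is a unit, since it equals $1$ at every prime. By \eqref{derivative} and $(z-\sigma)^2=0$,
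\[
0=(p'-1)p=(p'(\sigma)-1)\,p'(\sigma)(z-\sigma).
\]
It follows that $p=z-\sigma$ in this ring.

We may therefore add an element of $\fu$ to $p$ so that $p\equiv z-\sigma\pmod{\fc_S}$. Now (b) holds for $\mathcal F\cup\{S\}$.

Finally, replace $x_i$ by $x_i+t_2$ for each $i\in S$. The new $x_S$ is congruent to the chosen generators of $J_S$ modulo $J_S^2$. For $T\in\mathcal F$, the sequence $x_T$ is unchanged modulo $J_T^2$. So (a) and (d) hold for $\mathcal F\cup\{S\}$, and the induction is complete.
\end{proof}

\begin{proposition}\label{triple}
There is an admissible triple $(p,L,\delta)$ over $R$ of width at most $3c$ such that
\[
[L^{-\ell}]-[L^{-1}]=(-1)^c(\ell^c-1)\,\kappa(a;J)\qquad\text{for all }\ell\geq2 .
\]
\end{proposition}

\begin{proof}
Take the data of Lemma \ref{sheets}, and write $j$ for the subset $\{j\}$. The polynomial $\Pi=\prod_j(z-\tau_j)^2$ lies in each $\fc_j$. Replace $p$ by the sum of $\Pi$ and the remainder of $p$ on division by $\Pi$. Then $p$ is monic of degree $2c$, and (b) still holds for the subsets $\{j\}$. These are the only cases of (b) that we use. Put $B=R[z]/(p)$.

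Each $D_j$ lies in $\Spec B$, and $p'=1$ on it. Modulo $J_j$, the polynomial $p$ is the product of $z-\tau_j$ and a polynomial comaximal with it. Since $\Gamma_j$ is open and closed in $V(x_j)$, we can write
\[
V(x_jB)=D_j\sqcup D_j'
\]
with $D_j'$ closed. The complements of $D_j$ and $D_j'$ cover $\Spec B$, and $x_j$ is a unit on their intersection. Gluing trivial line bundles by $x_j$ gives an invertible module $L_j$ with a section $\delta_j$, equal to $1$ on the first open set and to $x_j$ on the second.

Put $L=L_1\otimes\cdots\otimes L_c$ and $\delta=\delta_1\otimes\cdots\otimes\delta_c$. The zero set of $\delta$ is $\bigcup_jD_j$. It misses $V(p')$ and has at most $c$ points in each geometric fibre. So $(p,L,\delta)$ is admissible, of width at most $3c$.

Let $C_j$ be the complex $L_j^{-1}\to B$ given by $\delta_j$, and let $u_j\in K_0(B)$ be its class. The class of $L_j^{-1}$ in $K_0(B)$ is $1-u_j$. The complex $C_j\otimes C_j$ is the summand supported on $D_j$ of the Koszul complex $K(x_j,x_j)$ over $B$. Since $K(x_j,x_j)\cong K(x_j,0)\cong K(x_j)\oplus K(x_j)[1]$, we have $u_j^2=0$. Hence the class of $L^{-\ell}$ in $K_0(B)$ is
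\begin{equation}\label{expand}
\prod_j(1-\ell u_j)=\sum_{T\subset[c]}(-\ell)^{|T|}\prod_{j\in T}u_j .
\end{equation}

Let $T$ be nonempty. By (c), the complex $C_T=\bigotimes_{j\in T}C_j$ is acyclic outside $D_T$. Near $D_T$ it is the Koszul complex on $x_T$. So it is the summand of $K(x_T;J_T)\otimes_RB$ supported on $D_T$.

Choose $e$ such that $J_T^e$ annihilates the homology of $K(x_T;J_T)$, and choose $j\in T$. By Hensel's lemma, the simple root $\tau_j$ of $p$ over $\Gamma_T$ lifts to $R/J_T^e$. Thus the direct factor of $B/J_T^eB$ supported on $D_T$ is $R/J_T^e$. As $B$ is flat over $R$, the composite
\[
K(x_T;J_T)\to K(x_T;J_T)\otimes_RB\to C_T
\]
is a quasi-isomorphism of complexes of $R$-modules.

Restriction of scalars therefore sends $\prod_{j\in T}u_j$ to $\kappa(x_T;J_T)$. By (d) and Lemma \ref{kappa}, this class is zero for $T\neq[c]$, and equals $\kappa(a;J)$ for $T=[c]$. Now \eqref{expand} gives
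\[
[L^{-\ell}]=[R^{2c}]+(-\ell)^c\kappa(a;J)\qquad\text{in }K_0(R)
\]
for every $\ell\geq1$, and the result follows.
\end{proof}

\section{Main results}

We return to $R=A/I$. This ring is Cohen--Macaulay and equidimensional of dimension $d$. Theorem B is the case $M=R$ of the following result.

\begin{theorem}\label{criterion}
Assume that $d\geq1$ and $n\geq5d$. Suppose that
\[
\gamma(I)+[M^2]-[M]\in H(R)
\]
for some invertible $R$-module $M$. Then $I$ is a set-theoretic complete intersection.
\end{theorem}

\begin{proof}
Call $\alpha\in K_0(R)$ \emph{attainable} if, for every thickening $I'$, there is a thickening $I''$ with $\gamma(I'')=\gamma(I')+\alpha$. Zero is attainable, and so is a sum of attainable classes. Since $r-d\geq3d$, Proposition \ref{thicken} applies to every admissible triple of width at most $3d$.

The triple $(z,M^{-1},0)$ is admissible of width $2$. Hence $[M^2]-[M]$ is attainable. This is Ferrand's construction.

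Let $J\subset R$ be a local complete intersection ideal of height $c\geq1$ with $J/J^2$ free. Then $c\leq d$. By Lemma \ref{kappa}(3) and (4), both $[R/J]$ and $-[R/J]$ are Koszul classes of sequences of length $c$. Proposition \ref{triple} shows that
\[
\pm(\ell^c-1)[R/J]
\]
is attainable for every $\ell\geq2$. If $c=1$, take $\ell=2$. If $c\geq2$, take $\ell=2$ and $\ell=2^c-1$; the two resulting integers $\ell^c-1$ are coprime. In either case $\pm[R/J]$ is attainable.

Thus every element of $H(R)$ is attainable. By hypothesis, $-\gamma(I)$ is the sum of $[M^2]-[M]$ and an element of $H(R)$. So some thickening $I'$ has $\gamma(I')=0$, and Lemma \ref{finish} applies.
\end{proof}

The conormal module of a curve need not be free. The next lemma deals with this by a divisibility argument.

\begin{lemma}\label{curves}
Let $k$ be algebraically closed of characteristic different from $2$, and let $d\geq3$. Let $\fa\subset R$ be a local complete intersection ideal of height $d-1$. Then $[N]\in H(R)$ for every invertible $R/\fa$-module $N$.
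\end{lemma}

\begin{proof}
Put $C=R/\fa$, a Cohen--Macaulay ring of dimension one. Choose an element of $N$ that generates it at every minimal prime of $C$. This gives an exact sequence
\[
0\to C\to N\to R/J\to0,
\]
where $J$ is either $R$ or a local complete intersection ideal of height $d$. Here we use that projective modules of constant rank over an Artinian ring are free. For the same reason $J/J^2$ is free. Hence
\begin{equation}\label{twist}
[N]\equiv[C]\pmod{H(R)}
\end{equation}
for every invertible $C$-module $N$. It remains to show that $[C]\in H(R)$.

Let $M$ be any invertible $C$-module. Since $\dim C=1$ and $\fa/\fa^2$ has rank at least two, we can write $\fa/\fa^2=M\oplus M'$. Let $\widehat R$ be the $\fa$-adic completion of $R$. Lift $M'$ to a projective $\widehat R$-module, and lift its inclusion in $\fa/\fa^2$ to a map into $\fa\widehat R$. Let $\fb$ be the image of this map. For $e\geq0$, let $\fa_e\subset R$ be the preimage of $\fb+\fa^e\widehat R$.

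Locally there are generators $y_1,\ldots,y_{d-1}$ of $\fa$ with $\fa_e=(y_1^e,y_2,\ldots,y_{d-1})$. So $\fa_e$ is a local complete intersection ideal for $e\geq1$, and $\fa_e/\fa_{e+1}\cong M^e$ for $e\geq0$. By \eqref{twist},
\[
[R/\fa_e]\equiv e[C]\pmod{H(R)}.
\]
For $e\geq1$, the exact sequence $0\to M'\to\fa_e/\fa\fa_e\to M^e\to0$ gives
\[
\det(\fa_e/\fa\fa_e)\cong\det(\fa/\fa^2)\otimes M^{e-1}.
\]

The group $\Pic C$ is $2$-divisible. Indeed, the Kummer sequence embeds $\Pic(C)/2$ in $H^2_{\text{\'et}}(\Spec C,\mu_2)$. This group vanishes because $\Spec C$ is affine of dimension one and of finite type over an algebraically closed field \cite[Theorem VI.7.2]{Mil}.

So for $e=2$, and again for $e=3$, we can choose $M$ to make the above determinant trivial. Then $\fa_e/\fa\fa_e$ is free over $C$, and hence $\fa_e/\fa_e^2$ is free over $R/\fa_e$. Therefore $2[C]$ and $3[C]$ lie in $H(R)$, and so does $[C]$.
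\end{proof}

We can now prove Theorem A.

\begin{theorem}\label{threefold}
Let $k$ be algebraically closed of characteristic different from $2$. If $d=3$ and $n\geq15$, then $I$ is a set-theoretic complete intersection.
\end{theorem}

\begin{proof}
Put $M=\det(I/I^2)^{-1}$ and $\alpha=\gamma(I)+[M^2]-[M]$. This class has rank zero and trivial determinant. By Serre's theorem, $\alpha=[P]-[R^3]$ for a projective module $P$ of rank $3$ with $\bigwedge^3P\cong R$.

Choose $\psi\colon P\to R^2$ as in Lemma \ref{generic}(2). Let $\fa$ be its ideal of maximal minors and $N$ its cokernel. In suitable local bases,
\[
\psi=\begin{pmatrix}1&0&0\\0&x&y\end{pmatrix}
\qquad\text{and}\qquad\fa=(x,y).
\]
Since $R$ is Cohen--Macaulay and $\dim R/\fa\leq1$, the sequence $x,y$ is regular at each point of $V(\fa)$. So either $\fa=R$ and $N=0$, or $\fa$ is a local complete intersection ideal of height $2$ and $N$ is an invertible $R/\fa$-module.

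Contraction with $\bigwedge^2\psi$ gives a map $\bigwedge^3P\to P$. The local description shows that
\[
0\to\textstyle\bigwedge^3P\to P\xrightarrow{\ \psi\ }R^2\to N\to0
\]
is exact. Hence $\alpha=-[N]$, which lies in $H(R)$ by Lemma \ref{curves}. The result follows from Theorem \ref{criterion}.
\end{proof}

For smooth varieties the argument also applies in higher dimensions, under a condition that is vacuous when $d=3$.

\begin{corollary}\label{smooth}
Let $k$ be algebraically closed of characteristic zero. Let $Z\subset\Aff^n_k$ be a smooth closed subvariety of dimension $d\geq3$, with $n\geq5d$. If $\CH^j(Z)=0$ for $2\leq j\leq d-2$, then $Z$ is a set-theoretic complete intersection.
\end{corollary}

\begin{proof}
Write $Z=\Spec R$ and filter $K_0(R)$ by codimension of support. The $j$-th graded piece is a quotient of $\CH^j(Z)$, and a class of rank zero and trivial determinant is supported in codimension at least two \cite[Examples 15.1.5 and 15.3.6]{Ful}. By hypothesis, such a class is supported in dimension at most one.

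By a theorem of Hironaka \cite{Hir}, every $1$-cycle on a smooth projective variety of dimension at least three over $k$ is rationally equivalent to an integral combination of smooth curves. Apply this to a smooth compactification of $Z$. Every class of rank zero and trivial determinant is then an integral combination of classes of smooth curves and closed points. It lies in $H(R)$ by Lemma \ref{curves}. Now use Theorem \ref{criterion} with $M=\det(I/I^2)^{-1}$.
\end{proof}

The following example shows the construction in a case where it is explicit and where Ferrand's construction has no effect on the conormal class.

\begin{example}\rm
Let
\[
R=\mathbb C[a_1,a_2,b_1,b_2,s]/\bigl(s(1-s)-a_1b_1-a_2b_2\bigr),\qquad J=(a_1,a_2,s).
\]
The element $a_1$ is prime and $R[a_1^{-1}]$ is factorial, so $\Pic R=0$. The class $[R/J]$ is nonzero, because $V(J)$ meets the real $4$-sphere $\{b_i=\bar a_i,\ s\in\mathbb R\}$ transversally in a single point.

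Consider the polynomial
\[
p=(z-z^2-a_1b_1)(1-2z)+4a_1b_1(z-s).
\]
It is congruent to $z$ modulo $(a_1,z^2)$, and to $z-s$ modulo $(a_2,(z-s)^2)$. On the triple cover defined by the monic polynomial $p/2$, the ideals $(a_1,z)$ and $(a_2,z-s)$ define Cartier divisors $D_1$ and $D_2$. They avoid the ramification locus and meet in a copy of $V(J)$.

Take $L=\mathcal O(D_1+D_2)$ with its canonical section. The computation in Proposition \ref{triple} gives $[L^{-\ell}]-[L^{-1}]=(\ell^2-1)[R/J]$. The exponents $2$ and $3$ therefore change the conormal class by $3[R/J]$ and $8[R/J]$.
\end{example}

\subsection{Questions}
The bound $n\geq15$ comes from the width of our triples, and we have not tried to optimize it. Reaching the smallest codimensions seems to need a different construction.

\begin{question}
Does Theorem \ref{threefold} hold for all $n\geq5$?
\end{question}

In Theorem \ref{threefold}, the assumptions on the infinite field $k$ are used only for the $2$-divisibility of Picard groups in Lemma \ref{curves}.

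\begin{question}
Does Theorem \ref{threefold} hold over $\mathbb R$ and over number fields?
\end{question}

For $d\geq4$ our argument does not reach the classes of rank zero and trivial determinant that lie outside $H(R)$. An extension of Proposition \ref{system} to covers generated by several elements might provide them.

\begin{question}
Does every smooth complex affine variety admit a closed embedding into an affine space as a set-theoretic complete intersection?
\end{question}

\end{document}
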